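\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\newcommand{\NN}{\mathbb N}
\newcommand{\FF}{\mathbb F}
\newcommand{\Af}{\mathbb A}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The asymptotic dimension of Hilbert schemes of points}
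\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, by slicing monomial ideals along a product of two linear forms, the asymptotic dimension of the Hilbert scheme of $d$ points in affine $n$-space. In characteristic zero and for every $n\geq 3$, this dimension is $c_nd^{2-2/n}+O(d^{2-3/n})$, where $c_n=n^2/(4(n!)^{2/n})$. For three-space it is $(3d/4)^{4/3}+O(d)$. Thus the families constructed by Iarrobino in 1972 are asymptotically as large as possible. The exponent was found by Brian\c con and Iarrobino in 1978, but the previous bounds for the constant differed by a factor of four even when $n=3$.
\end{abstract}

\maketitle

\section*{Introduction}

The Hilbert scheme $\Hilb^d(\Af^n)$ parametrizes the ideals of colength $d$ of a polynomial ring $S=K[x_1,\dots,x_n]$. It is a basic object in commutative algebra and algebraic geometry, because it governs the deformations of finite algebras and of commuting matrices. By a theorem of Fogarty \cite{Fo}, it is smooth and irreducible of dimension $2d$ when $n=2$. When $n\geq 3$ and $d$ is large it is reducible, and most of its ideals are not limits of ideals of distinct points.

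One of the oldest open problems on this scheme is to find its dimension, at least asymptotically in $d$. In other words, one asks on how many parameters an ideal of colength $d$ can depend. Let $\mm=(x_1,\dots,x_n)$ and
\[
c_n=\frac{n^2}{4\,(n!)^{2/n}}.
\]
The results on this problem of which we are aware fall into three groups.\\
(1) Iarrobino \cite{Ia1} observed that every vector space between $\mm^{a+1}$ and $\mm^a$ is an ideal. The resulting Grassmannians show that the dimension is at least $(c_n+o(1))d^{2-2/n}$. He later found further large families, made of compressed algebras \cite{Ia2}.\\
(2) Brian\c con and Iarrobino \cite{BrIa} proved that the dimension is $O(d^{2-2/n})$, so that only the constant remained to be found. They also conjectured that $\mm^a$ has the largest tangent space among the ideals with its colength.\\
(3) For $n=3$, where $c_3=0.681\ldots$, Ramkumar and Sammartano \cite{RaSa} lowered the upper bound for the constant to $3.64$. Mackenzie and Rezaee \cite{MaRe} then proved the above conjecture in three variables, which lowers it to $4c_3=2.725\ldots$

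A bound on all tangent spaces cannot go further. Indeed, the tangent space at $\mm^a$ has dimension $\binom{n+a-1}{n-1}\binom{n+a-2}{n-1}$, which is asymptotic to $4c_nd^{2-2/n}$.

In this paper we close the gap for every $n\geq 3$, when $K$ has characteristic zero. A related technique appears in the study of Hilbert functions. Building on work of Abedelfatah \cite{Ab}, Caviglia and Sbarra \cite[Sect.~4]{CaSb} compare an ideal $J$ with an extremal one by cutting it into the slices $(J:l_1\cdots l_{h-1})+(l_h)$, where the $l_i$ are linear forms. They replace $J$ by the direct sum of its slices, and then argue one degree at a time with ideals which are determined by their Hilbert functions. Like them, we use slices, here to bound the local dimension of the Hilbert scheme, but each of our slices removes two linear forms $x$ and $y$ at once. The ideal $\mm^a$ then has only about half as many slices, and they live on the pair of planes $xy=0$ rather than on one plane. This costs nothing, because modules over a pair of planes depend on no more parameters than modules over a plane, see Proposition \ref{base}.

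Our first result, Theorem \ref{local}, bounds the dimension of $\Hilb^d(\Af^n)$ at any monomial ideal in terms of the endomorphisms of the direct sum of its slices.

The second half of the paper estimates these endomorphisms for strongly stable ideals. The case $n=3$ is the most delicate one, and it rests on an inequality for lex-segment ideals in two variables. We conclude, in Theorem \ref{main}, that
\[
\dim\Hilb^d(\Af^n)=c_n\,d^{2-2/n}+O(d^{2-3/n})\qquad\text{for all } n\geq 3,
\]
and that the same estimate holds for the locus of the ideals supported at the origin.

\section{Monomial ideals and their slices}

Let $K$ be an algebraically closed field of characteristic zero, let $n\geq 3$, and let $S=K[x_1,\dots,x_n]$. The ideals of $S$ which we consider are proper and have finite colength. We write $[I]$ for the point of $\Hilb^d(\Af^n)$ defined by $I$, and $a_+$ for $\max\{a,0\}$.

A monomial ideal $I$ is \emph{strongly stable} if $x_jw\in I$ implies $x_iw\in I$, for all monomials $w$ and all $i<j$. We mostly use this in the following form, without further mention. If a monomial is not in $I$, then neither are its divisors, nor the monomials obtained from it by replacing a variable with one of larger index.

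\begin{remark}\label{stable}
Every irreducible component of $\Hilb^d(\Af^n)$ contains a strongly stable ideal. A component is closed and invariant under the connected group $\GL_n$, and an initial ideal is a limit under a one-parameter subgroup of $\GL_n$. Hence the component contains a monomial ideal, and also the generic initial ideal of the latter. In characteristic zero generic initial ideals are strongly stable, see \cite[Sect.~15.9]{Ei}.
\end{remark}

\begin{remark}\label{adhm}
Let $\mathcal C$ be the variety of $n$-tuples of commuting $d\times d$ matrices. The pairs $(T,v)$, where $T\in\mathcal C$ and $v\in K^d$ is a cyclic vector for $T$, form an open subset of $\mathcal C\times\Af^d$. This subset is a principal $\GL_d$-bundle over $\Hilb^d(\Af^n)$, see for instance \cite[Sect.~3]{JeSi}. Therefore, if $T$ represents the multiplications by the variables in a basis of $S/I$, one has
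\[
\dim_{[I]}\Hilb^d(\Af^n)=\dim_T\mathcal C+d-d^2.
\]
\end{remark}

From now on we write $x,y,z$ for $x_{n-2},x_{n-1},x_n$, and we let
\[
A=K[x,y,z]/(xy).
\]
The ring $A$ has a basis consisting of the monomials in $x,y,z$ which are not divisible by $xy$. Every monomial of $S$ can be written uniquely as $\sigma p$, where $p$ is a monomial of this basis and $\sigma=u(xy)^j$, with $u$ a monomial in $x_1,\dots,x_{n-3}$ and $j\geq 0$. When $n=3$ the only such $u$ is $1$.

\begin{definition}\label{slices}
Let $I\subset S$ be a monomial ideal, and let $\Sigma(I)$ be the set of the monomials $\sigma=u(xy)^j$ which are not in $I$. For $\sigma\in\Sigma(I)$, the \emph{slice} $I_{[\sigma]}$ is the ideal of $A$ spanned by the basis monomials $p$ such that $\sigma p\in I$. We let
\[
G(I)=\bigoplus_{\sigma\in\Sigma(I)}A/I_{[\sigma]},\qquad m(I)=|\Sigma(I)|,\qquad \eps(I)=\dim_K\End_A(G(I)).
\]
Furthermore, for $0\leq r\leq n$, we let $e_r(I)$ be the number of monomials in $x_1,\dots,x_r$ which are not in $I$. Thus $e_0(I)=1$, and $e_n(I)$ is the colength of $I$.
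\end{definition}

For $n=3$ the slices are just the images in $A$ of the ideals $I:(xy)^j$. In general, the factorization $\sigma p$ identifies the monomial basis of $G(I)$ with that of $S/I$. Under this identification $z$ acts in the same way on both modules.

\begin{remark}\label{colon}
Let $d$ be the colength of $I$. For $\sigma,\tau\in\Sigma(I)$ we have $\Hom_A(A/I_{[\sigma]},A/I_{[\tau]})\simeq (I_{[\tau]}:I_{[\sigma]})/I_{[\tau]}$. The colengths of the slices add up to $d$, hence
\[
\eps(I)=m(I)\,d-\sum_{\sigma,\tau\in\Sigma(I)}\dim_K A/(I_{[\tau]}:I_{[\sigma]}).
\]
\end{remark}

\begin{example}\label{power}
Let $n=3$ and $I=\mm^{2m}$. The slices are the ideals $\mm^{2(m-j)}A$, for $0\leq j<m$, and $\mm^{2t}A$ has colength $4t^2$. Therefore
\[
\eps(I)=md-\sum_{t=0}^{m-1}4t^2(m-t)=md-\frac{m^2(m^2-1)}{3}.
\]
\end{example}

\section{Slices and commuting matrices}

The variety of pairs of commuting $d\times d$ matrices, which parametrizes modules over a plane, has dimension $d^2+d$ \cite{MoTa}. We first show that the same bound holds for modules over $A$. The proof counts points over finite fields, in the spirit of Feit and Fine \cite{FeFi}. Pairs of matrices with $XY=YX=0$, without the third matrix, were counted by Huang \cite{Hu}.

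We need some facts on modules of finite length over $\FF_q[[z]]$, for which we refer to \cite[Ch.~II, Sects.~1 and 4]{Ma}. Such a module is isomorphic to $M_\lambda=\bigoplus_i\FF_q[[z]]/(z^{\lambda_i})$ for a unique partition $\lambda$, called its \emph{type}. Let $\lambda'$ be the conjugate partition and let $\langle\lambda,\mu\rangle=\sum_i\lambda'_i\mu'_i$. Then
\[
|\Hom(M_\lambda,M_\mu)|=q^{\langle\lambda,\mu\rangle}\qquad\text{and}\qquad |\Aut(M_\lambda)|\geq 2^{-|\lambda|}q^{\langle\lambda,\lambda\rangle}.
\]
By Hall's theorem, the number of submodules $U\subseteq M_\lambda$ such that $U$ has type $\mu$ and $M_\lambda/U$ has type $\nu$ is a polynomial in $q$, which depends only on $\lambda,\mu,\nu$ and has degree at most
\begin{equation}\label{hall}
\tfrac12\big(\langle\lambda,\lambda\rangle-\langle\mu,\mu\rangle-\langle\nu,\nu\rangle\big).
\end{equation}
In \cite{Ma} this degree is written as $n(\lambda)-n(\mu)-n(\nu)$, where $2n(\lambda)+|\lambda|=\langle\lambda,\lambda\rangle$.

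\begin{proposition}\label{base}
Let $\mathcal B$ be the variety of triples $(X,Y,Z)$ of commuting $d\times d$ matrices such that $XY=0$. Then $\dim\mathcal B\leq d^2+d$.
\end{proposition}

\begin{proof}
Let $\mathcal B^\circ\subseteq\mathcal B$ be the locus where $Z$ is nilpotent. It is cut out by $d$ equations, the coefficients of the characteristic polynomial of $Z$. Since $\mathcal B$ is a cone, each of its irreducible components contains the origin, and so it meets $\mathcal B^\circ$. By Krull's theorem, it is enough to prove that $\dim\mathcal B^\circ\leq d^2$.

The variety $\mathcal B^\circ$ is defined over $\mathbb Z$, and its dimension over $K$ equals its dimension over $\overline{\FF}_p$ for almost all primes $p$. By the Lang--Weil estimate \cite{LaWe}, it suffices to show that $\mathcal B^\circ$ has $O(q^{d^2})$ points over $\FF_q$. Here and below the implied constants depend only on $d$.

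A nilpotent matrix $Z$ of Jordan type $\lambda$ makes $\FF_q^d$ into a module $M\simeq M_\lambda$. The number of such matrices is $|\GL_d(\FF_q)|/|\Aut(M)|=O(q^{d^2-\langle\lambda,\lambda\rangle})$. We are left to show that the number of pairs $X,Y\in\End(M)$ with $XY=YX=0$ is $O(q^{\langle\lambda,\lambda\rangle})$.

Fix the types $\kappa$, $\pi$ and $\gamma$ of the kernel, image and cokernel of $X$; the number of choices is bounded in terms of $d$. A pair $(X,Y)$ is then determined by the following data:
\begin{itemize}
\item the submodule $U=\Ker X$, which has type $\kappa$ and quotient of type $\pi$;
\item the submodule $P=\im X$, which has type $\pi$ and quotient of type $\gamma$;
\item the isomorphism $M/U\to P$ induced by $X$;
\item the homomorphism $M/P\to U$ induced by $Y$.
\end{itemize}
By \eqref{hall}, the number of such data is $O(q^b)$, where
\begin{align*}
b&=\tfrac12\big(\langle\lambda,\lambda\rangle-\langle\kappa,\kappa\rangle-\langle\pi,\pi\rangle\big)+\tfrac12\big(\langle\lambda,\lambda\rangle-\langle\pi,\pi\rangle-\langle\gamma,\gamma\rangle\big)+\langle\pi,\pi\rangle+\langle\gamma,\kappa\rangle\\
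&=\langle\lambda,\lambda\rangle-\tfrac12\sum_i(\kappa'_i-\gamma'_i)^2\;\leq\;\langle\lambda,\lambda\rangle. \qedhere
\end{align*}
\end{proof}

We can now bound the local dimension of the Hilbert scheme. We introduce a new variable which specializes to $xy$, and we degenerate $S/I$ to $G(I)$ by means of a weight. This is the usual deformation to the normal cone of the hypersurface $xy=0$, written in terms of matrices.

\begin{theorem}\label{local}
Let $I\subset S$ be a monomial ideal of colength $d$. Then
\[
\dim_{[I]}\Hilb^d(\Af^n)\leq\eps(I)+2d+(n-3)\,e_{n-3}(I)\,d.
\]
\end{theorem}

\begin{proof}
We identify $K^d$ with $S/I$ by means of the monomial basis. For a monomial $w=u(xy)^jp$, factored as in Section 1, we let $\omega(w)=j$. For $t\in K$ we define matrices $T_1(t),\dots,T_n(t)$ and $F_0$ by
\[
T_i(t)\,w=t^{\,\omega(x_iw)-\omega(w)}\,x_iw,\qquad F_0\,w=xy\,w,
\]
where monomials of $I$ are read as zero. The exponents of $t$ are $0$ or $1$, so these matrices depend polynomially on $t$. The tuple $T(1)$ represents the multiplications by the variables on $S/I$. For $t\neq0$, the tuple $T(t)$ is the conjugate of $T(1)$ by the diagonal matrix $w\mapsto t^{\omega(w)}w$. Moreover,
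\[
T_{n-2}(t)\,T_{n-1}(t)=tF_0.
\]
Finally, $T_{n-2}(0)$, $T_{n-1}(0)$ and $T_n(0)$ are the multiplications by $x$, $y$ and $z$ on $G(I)$.

Let $\mathcal Z$ be an irreducible component of $\mathcal C$ which contains $T(1)$. By Remark \ref{adhm}, we have to prove that
\begin{equation}\label{goal}
\dim\mathcal Z\leq d^2+d+\eps(I)+(n-3)\,e_{n-3}(I)\,d.
\end{equation}
Let $\mathcal W$ be the closure of the set
\[
\big\{(T_1,\dots,T_n,F,t)\;:\;T\in\mathcal Z,\;\;t\neq0,\;\;F=t^{-1}T_{n-2}T_{n-1}\big\}.
\]
It is irreducible of dimension $\dim\mathcal Z+1$. At every point of $\mathcal W$, the matrices $T_1,\dots,T_n,F$ commute and $T_{n-2}T_{n-1}=tF$. Since $\mathcal Z$ is invariant under conjugation, $\mathcal W$ contains $(T(t),F_0,t)$ for all $t\neq0$. Hence it contains the point $\xi=(T(0),F_0,0)$. Let $\mathcal Y$ be an irreducible component of $\mathcal W\cap\{t=0\}$ through $\xi$, so that $\dim\mathcal Y=\dim\mathcal Z$.

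The matrices $T_{n-2},T_{n-1},T_n$ define a morphism $\mathcal Y\to\mathcal B$. Let $\mathcal Y'$ be a component through $\xi$ of the fiber containing $\xi$. By Proposition \ref{base} and the theorem on the dimension of fibers,
\[
\dim\mathcal Y'\geq\dim\mathcal Y-d^2-d.
\]
On $\mathcal Y'$ the $A$-module structure of $K^d$ is that of $G(I)$, so $F$ defines a morphism $\mathcal Y'\to\End_A(G(I))$. Let $\mathcal Y''$ be a component through $\xi$ of its fiber over $F_0$. Then
\[
\dim\mathcal Y''\geq\dim\mathcal Y'-\eps(I).
\]
On $\mathcal Y''$ only $T_1,\dots,T_{n-3}$ can vary, and each of them is an endomorphism of $G(I)$ as a module over $A[F_0]$. This module is generated by the $e_{n-3}(I)$ monomials in $x_1,\dots,x_{n-3}$ which are not in $I$. Thus its endomorphisms form a space of dimension at most $e_{n-3}(I)\,d$. It follows that $\dim\mathcal Y''\leq(n-3)\,e_{n-3}(I)\,d$, and \eqref{goal} is proven.
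\end{proof}

\section{Slices of strongly stable ideals}

In this section we bound $\eps(I)$ when $I$ is strongly stable. We begin with the case $n=3$, where we show that the value found in Example \ref{power} is an upper bound in general.

Recall that a strongly stable ideal $J$ of $R=K[x,z]$ is a lex-segment ideal. Namely, if $H(\lambda)=\dim_K(R/J)_\lambda$, then $x^az^{\lambda-a}\notin J$ precisely when $a<H(\lambda)$. In the next lemma an individual term on the left can be smaller than the corresponding term on the right. The proof shows that, in each degree of $R/J$, these losses are compensated by gains in other terms.

\begin{lemma}\label{lex}
Let $J\subset R=K[x,z]$ be a lex-segment ideal of finite colength, and let $r\geq1$ be such that $(xz)^{r-1}\notin J$ and $x^{2r}\in J$. For $0\leq t<r$, let $J^{(t)}=(J:(xz)^t)+(x^{2r-2t})$. Then
\[
\sum_{t=0}^{r-1}\dim_K R/(J:J^{(t)})\;\geq\;\sum_{t=0}^{r-1}\binom{2t+1}{2}.
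\]
\end{lemma}

\begin{proof}
Let $\alpha_t$ and $\eta_t$ be the least exponents such that $x^{\alpha_t}$ and $z^{\eta_t}$ belong to $J^{(t)}$. They are positive, because $(xz)^t\notin J$. We define
\begin{align*}
G_t&=\big|\{p\text{ monomial}\;:\;\deg p\geq2t,\;\;p\,x^{\alpha_t}\notin J\}\big|,\\
L_t&=\big|\{p\text{ monomial}\;:\;\deg p<2t,\;\;p\,z^{\eta_t}\in J\}\big|.
\end{align*}
There are $\binom{2t+1}2$ monomials of degree less than $2t$, therefore
\[
\dim_K R/(J:J^{(t)})\geq\binom{2t+1}2+G_t-L_t.
\]
We shall prove that $\sum_tG_t\geq\sum_tL_t$. Let $G_t(\lambda)$ count the monomials $p$ in the definition of $G_t$ for which $p\,x^{\alpha_t}$ has degree $\lambda$. Likewise, let $L_t(\lambda)$ count those in the definition of $L_t$ for which $p\,z^{\eta_t}$ has degree $\lambda$. Fix $\lambda$, and set
\[
\tau=H(\lambda),\qquad c=\lambda-\tau,\qquad \rho(b)=\sum_{i\geq0}(b-2i)_+\quad\text{for }b\in\mathbb Z.
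\]
It is enough to show that
\begin{equation}\label{sandwich}
\sum_{t=0}^{r-1}L_t(\lambda)\;\leq\;\min\{\rho(c),\rho(\tau-2)\}\;\leq\;\sum_{t=0}^{r-1}G_t(\lambda).
\end{equation}

We start with the first inequality. Suppose that $L_t(\lambda)\neq0$, so that $\lambda\leq\eta_t+2t-1$ and $J$ contains a monomial of degree $\lambda$. The monomials counted by $L_t(\lambda)$ have degree $\lambda-\eta_t$, and their exponent of $x$ is at least $\tau$. Hence
\[
L_t(\lambda)=\lambda-\eta_t+1-\tau.
\]
By the minimality of $\eta_t$ we have $x^tz^{t+\eta_t-1}\notin J$. Thus every monomial of degree $\lambda$ in $J$ has exponent of $x$ greater than $t$, that is, $t\leq\tau-1$. Furthermore,
\[
L_t(\lambda)\leq2t-\tau=(\tau-2)-2(\tau-1-t).
\]
Summing over $t$ gives $\sum_tL_t(\lambda)\leq\rho(\tau-2)$. Next, $(xz)^{r-1}\notin J$ implies $x^tz^{2r-2-t}\notin J$, whereas $x^tz^{t+\eta_t}\in J$. Hence $\eta_t\geq2(r-t)-1$, and
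\[
L_t(\lambda)=c+1-\eta_t\leq c-2(r-1-t).
\]
Summing over $t$ gives $\sum_tL_t(\lambda)\leq\rho(c)$.

For the second inequality, let $0\leq t\leq\min\{c,r-1\}$. Since $\lambda-t\geq\tau$, we have $x^{\lambda-t}z^t\in J$. Since $(xz)^t\notin J$, it follows that $\lambda>2t$ and $\alpha_t\leq\lambda-2t$. Thus every monomial of degree $\lambda$ which is not in $J$ and is divisible by $x^{\alpha_t}$ contributes to $G_t(\lambda)$. In other words, $G_t(\lambda)=(\tau-\alpha_t)_+$.

If $c\leq r-1$, we use $\alpha_t\leq\lambda-2t$ and obtain
\[
\sum_tG_t(\lambda)\geq\sum_{t=0}^{c}(2t-c)_+=\rho(c).
\]
If $c\geq r$, we use $\alpha_t\leq2r-2t$ and obtain
\[
\sum_tG_t(\lambda)\geq\sum_{t=0}^{r-1}(\tau-2r+2t)_+=\sum_{i=0}^{r-1}(\tau-2-2i)_+=\rho(\tau-2).
\]
The last equality holds because $x^{2r}\in J$ forces $\tau\leq2r$. This proves \eqref{sandwich}.
\end{proof}

\begin{proposition}\label{three}
Let $I\subset K[x,y,z]$ be a strongly stable ideal of colength $d$, and let $m=m(I)$. Then
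\[
\eps(I)\leq md-\frac{m^2(m^2-1)}3.
\]
\end{proposition}

\begin{proof}
Here $m$ is the least integer such that $(xy)^m\in I$. We write $I_{[j]}$ for the slice which corresponds to $(xy)^j$. Fix $j<m$ and let $r=m-j$. We count the basis monomials of $A$ which are not in $I_{[j]}:I_{[j+t]}$, for $0\leq t<r$.

Let $J\subset K[x,z]$ be spanned by the monomials $p$ such that $(xy)^jp\in I$. It is a lex-segment ideal of finite colength. From $(xy)^{m-1}\notin I$ we get $(xz)^{r-1}\notin J$. From $(xy)^m\in I$ we get $x^{2r-2t}\in I_{[j+t]}$ for all $0\leq t<r$, and in particular $x^{2r}\in J$. Also, $(xy)^j(xz)^tp\in I$ implies $(xy)^{j+t}p\in I$. Therefore Lemma \ref{lex} applies to $J$, and $J^{(t)}\subseteq I_{[j+t]}$. Consequently, a monomial of $K[x,z]$ which is not in $J:J^{(t)}$ is not in $I_{[j]}:I_{[j+t]}$ either. As $t$ varies, these monomials contribute at least $\sum_{t<r}\binom{2t+1}2$ to our count.

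We now consider the monomials divisible by $y$. Let $\beta\geq1$ be the least exponent such that $y^\beta\in I_{[j+t]}$. Then $x^{j+t}y^{j+t+\beta-1}\notin I$, hence $x^jy^{j+\beta+2t-1}\notin I$. It follows that $y^\beta p\notin I_{[j]}$ for every monomial $p$ in $y,z$ of degree less than $2t$. Exactly $\binom{2t}2$ of these monomials are divisible by $y$.

Since $\binom{2t+1}2+\binom{2t}2=4t^2$, we conclude that
\[
\sum_{j=0}^{m-1}\sum_{t=0}^{m-j-1}\dim_KA/(I_{[j]}:I_{[j+t]})\;\geq\;\sum_{t=0}^{m-1}4t^2(m-t)=\frac{m^2(m^2-1)}3.
\]
The statement follows from Remark \ref{colon}.
\end{proof}

When $n\geq4$ it is enough to control the number of slices. We use the following elementary observation.

\begin{remark}\label{simplex}
Let $\nu_1,\dots,\nu_r$ be positive real numbers and let $W\subset\NN^r$ be a finite set. Define $\kappa\geq0$ by $|W|=\kappa^r/(r!\,\nu_1\cdots\nu_r)$. Then
\[
\sum_{w\in W}\sum_{i=1}^r\nu_i\big(w_i+\tfrac12\big)\geq\frac r{r+1}\,\kappa\,|W|.
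\]
Indeed, the left-hand side is the integral of the linear function $\ell(\xi)=\sum_i\nu_i\xi_i$ over the union of the cubes $w+[0,1]^r$. Among the subsets of $\mathbb R_{\geq0}^r$ of volume $|W|$, this integral is smallest on the simplex $\{\ell\leq\kappa\}$, where it equals the right-hand side.
\end{remark}

Part (1) of the next lemma is a coarse form of a known type of bound, cf.\ \cite{BrIa,ElRoVa}. We include its short proof, which is the model for that of part (2).

\begin{lemma}\label{count}
Let $I\subset S$ be a strongly stable ideal of colength $d$, and let $k=(n!\,d)^{1/n}$. Then, {\rm (1)} $e_r(I)\leq k^r/r!$ for all $0\leq r\leq n$; {\rm (2)} if $n\geq4$, one has
\[
m(I)\leq\frac{(k+1)^{n-2}}{2\,(n-2)!}.
\]
\end{lemma}

\begin{proof}
(1) We write $e_r$ for $e_r(I)$. Let $1\leq r<n$, and let $W\subset\NN^r$ be the set of the exponents of the monomials in $x_1,\dots,x_r$ which are not in $I$. For $w\in W$ and $0\leq t\leq w_r$, we replace $x_r^t$ by $x_{r+1}^t$ in the monomial with exponent $w$. This produces distinct monomials which are not in $I$, so $e_{r+1}\geq\sum_W(w_r+1)$.

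If $w\in W$ and $w_i>w_r$, then exchanging $w_i$ and $w_r$ gives another element of $W$. Hence $\sum_Ww_i\leq\sum_Ww_r$ for all $i$. Writing $e_r=\kappa^r/r!$, we obtain from Remark \ref{simplex} that
\[
r\,e_{r+1}\geq\sum_{w\in W}\sum_{i=1}^r\big(w_i+\tfrac12\big)\geq\frac r{r+1}\,\kappa\,e_r,
\]
that is, $e_{r+1}\geq\kappa^{r+1}/(r+1)!$. Thus $(r!\,e_r)^{1/r}$ is a non-decreasing function of $r\geq1$, and its value at $r=n$ is $k$. The case $r=0$ is trivial.

(2) Let $r=n-2\geq2$ and $m=m(I)$. We identify $u(xy)^j\in\Sigma(I)$ with $(u_1,\dots,u_{r-1},j)\in\NN^r$, where $u_i$ is the exponent of $x_i$ in $u$. We let
\[
U=\sum_{\Sigma(I)}u_{r-1}\qquad\text{and}\qquad V=\sum_{\Sigma(I)}(2j+1).
\]
Each $u(xy)^j\in\Sigma(I)$ yields two sets of monomials which are not in $I$. The first consists of the $2j+1$ monomials $ux^ay^b$ with $a\leq b$ and $a+b\in\{2j-1,2j\}$. The second consists of the $u_{r-1}$ monomials $(u/x_{r-1}^t)\,x^{j+t}y^j$ with $1\leq t\leq u_{r-1}$. Each of these monomials determines the set it belongs to, as well as $u$ and $j$. Therefore
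\[
U+V\leq e_{n-1}.
\]

By exchanging exponents as in (1), we have $\sum_{\Sigma(I)}u_i\leq U$ for all $i<r$. We claim that $U\leq V$. Fix $u_1,\dots,u_{r-2}$ and $\lambda=u_{r-1}+2j$, and consider the elements of $\Sigma(I)$ with these values, if there are any. Since we may replace $x_{r-1}^2$ by $xy$, their values of $j$ form an interval which ends at $\lfloor\lambda/2\rfloor$. The average of $j$ on this interval is at least $(\lambda-1)/4$. So the average of $2j+1-u_{r-1}=4j+1-\lambda$ is non-negative, and the claim follows.

Now write $m=\kappa^r/(2\cdot r!)$ and apply Remark \ref{simplex} with the weights $(1,\dots,1,2)$. Since $r\geq2$ and $U\leq V$, we get
\[
\frac r{r+1}\,\kappa\,m\;\leq\;(r-1)U+V+\frac{r-1}2\,m\;\leq\;\frac r2\,(U+V+m)\;\leq\;\frac r2\,(e_{n-1}+m).
\]
In other words, $\kappa^{n-1}\leq(n-1)!\,(e_{n-1}+m)$. The map $u(xy)^j\mapsto ux^j$ shows that $m\leq e_{n-2}$. Hence, by (1),
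\[
\kappa^{n-1}\leq k^{n-1}+(n-1)k^{n-2}\leq(k+1)^{n-1},
\]
and $\kappa\leq k+1$, as desired.
\end{proof}

\begin{proposition}\label{higher}
Let $n\geq4$, let $I\subset S$ be a strongly stable ideal of colength $d$, and let $k=(n!\,d)^{1/n}$. Then
\[
\eps(I)\leq\frac{(k+1)^{2n-2}}{4\,((n-1)!)^2}+\frac{(k+1)^{2n-3}}{2\,(n-1)!\,(n-2)!}.
\]
\end{proposition}

\begin{proof}
For a monomial $w$ in $x_1,\dots,x_{n-1}$, let $h(w)$ be the least exponent such that $wz^{h(w)}\in I$. As a $K[z]$-module, $G(I)$ is the direct sum of the modules $K[z]/(z^{h(w)})$. For $\sigma\in\Sigma(I)$ we have $z^{h(\sigma)}\in I_{[\sigma]}$, hence
\[
\dim_K\Hom_A\big(A/I_{[\sigma]},G(I)\big)\leq\dim_K\big(0:_{G(I)}z^{h(\sigma)}\big)=\sum_w\min\{h(\sigma),h(w)\}.
\]
For $s\geq0$, let $m_s$ be the number of $\sigma\in\Sigma(I)$ with $h(\sigma)>s$, and let $N_s$ be the number of $w$ with $h(w)>s$. Summing the above inequality over $\sigma$, we obtain
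\[
\eps(I)\leq\sum_{s}m_sN_s,
\]
where $s$ ranges over the integers such that $I:z^s$ is a proper ideal.

The ideal $I:z^s$ is strongly stable and $m_s=m(I:z^s)$. If $d_s$ denotes its colength, then $N_s=d_s-d_{s+1}$. By Lemma \ref{count}\,(2) we have $m_s\leq\varphi(d_s)$, where $\varphi$ is the increasing function
\[
\varphi(\delta)=\frac{\big((n!\,\delta)^{1/n}+1\big)^{n-2}}{2\,(n-2)!}.
\]
Since $N_s\leq N_0$, it follows that
\[
\eps(I)\leq\sum_s\varphi(d_{s+1})(d_s-d_{s+1})+N_0\sum_s\big(\varphi(d_s)-\varphi(d_{s+1})\big)\leq\int_0^d\varphi(\delta)\,\mathrm d\delta+N_0\,\varphi(d).
\]
The substitution $\delta=\kappa^n/n!$ gives
\[
\int_0^d\varphi(\delta)\,\mathrm d\delta=\int_0^k\frac{(\kappa+1)^{n-2}\,\kappa^{n-1}}{2\,(n-2)!\,(n-1)!}\,\mathrm d\kappa\leq\frac{(k+1)^{2n-2}}{4\,((n-1)!)^2}.
\]
Finally, $N_0=e_{n-1}(I)\leq k^{n-1}/(n-1)!$ by Lemma \ref{count}\,(1), and this bounds $N_0\,\varphi(d)$ by the second term in the statement.
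\end{proof}

\section{Dimension of Hilbert schemes of points}

We now combine the results of the previous sections. We denote by $\Hilb^d_0(\Af^n)$ the closed subset of $\Hilb^d(\Af^n)$ which consists of the $\mm$-primary ideals. The lower bound in the following theorem is Iarrobino's \cite{Ia1}, and we recall its proof for completeness.

\begin{theorem}\label{main}
Let $K$ be an algebraically closed field of characteristic zero and let $n\geq3$. Then, {\rm (1)} as $d\to\infty$, both $\dim\Hilb^d(\Af^n)$ and $\dim\Hilb^d_0(\Af^n)$ are equal to
\[
\frac{n^2}{4\,(n!)^{2/n}}\;d^{\,2-2/n}+O\big(d^{\,2-3/n}\big),
\]
where the implied constant depends only on $n$; {\rm (2)} for every $d\geq1$, one has
\[
\dim\Hilb^d(\Af^3)\leq\Big(\frac{3d}4\Big)^{4/3}+\frac{7d}3.
\]
\end{theorem}

\begin{proof}
The proof consists of four steps.

(a) Let $k=(n!\,d)^{1/n}$. Then
\[
c_n\,d^{2-2/n}=\frac{k^{2n-2}}{4\,((n-1)!)^2},
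\]
and the error term in (1) is $O(k^{2n-3})$. For $n=3$, the main term is $(3d/4)^{4/3}$ and the error term is $O(d)$. Since $\Hilb_0^d(\Af^n)\subseteq\Hilb^d(\Af^n)$, we need a lower bound for the dimension of the former and an upper bound for that of the latter.

(b) We prove the lower bound. Let $d>n$, and let $a\geq1$ be the largest integer such that $\binom{n+a}n\leq d$, so that $a=k+O(1)$. Let $\pp=(x_1,\dots,x_{n-1})$, and set
\[
N=\dim_K\pp_a=\binom{n+a-1}{n-1}-1,\qquad v=\lfloor N/2\rfloor,\qquad b=a+1+v+d-\binom{n+a}n.
\]
The ideal $\pp\mm^a+(x_n^b)$ has colength $d+v$. For every subspace $V\subseteq\pp_a$ of dimension $v$, the sum $V+\pp\mm^a+(x_n^b)$ is an $\mm$-primary ideal of colength $d$, and its component of degree $a$ is $V$. We obtain an injective morphism from a Grassmannian to $\Hilb^d_0(\Af^n)$. Hence
\[
\dim\Hilb_0^d(\Af^n)\geq v(N-v)=\frac{k^{2n-2}}{4\,((n-1)!)^2}+O(k^{2n-3}).
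\]

(c) We prove the upper bound for $n=3$. By Remark \ref{stable}, there is a strongly stable ideal $I$ such that $\dim\Hilb^d(\Af^3)=\dim_{[I]}\Hilb^d(\Af^3)$. Let $m=m(I)$. Theorem \ref{local} and Proposition \ref{three} give
\[
\dim\Hilb^d(\Af^3)\leq md-\frac{m^4}3+\frac{m^2}3+2d.
\]
As a function of a real variable $m\geq0$, the expression $md-m^4/3$ attains its maximum at $m=(3d/4)^{1/3}$, where its value is $(3d/4)^{4/3}$. Furthermore $m^2\leq d$, because no divisor of $(xy)^{m-1}$ is in $I$. This proves (2), and also (1) when $n=3$.

(d) Finally, let $n\geq4$, and choose a strongly stable ideal $I$ as in (c). By Lemma \ref{count}\,(1), we have
\[
2d+(n-3)\,e_{n-3}(I)\,d=O(k^{2n-3}).
\]
Thus Theorem \ref{local} and Proposition \ref{higher} yield
\[
\dim\Hilb^d(\Af^n)\leq\frac{k^{2n-2}}{4\,((n-1)!)^2}+O(k^{2n-3}).
\]
Together with (b), this completes the proof.
\end{proof}

\begin{remark}
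The completed local ring of a Hilbert scheme of points at a closed point depends only on the formal neighborhood of the corresponding subscheme. Therefore the estimates for $\dim\Hilb^d(\Af^n)$ in Theorem \ref{main} hold, unchanged, for the Hilbert scheme of $d$ points of any smooth quasi-projective variety of dimension $n\geq3$ over $K$.
\end{remark}

We used the hypothesis on the characteristic only in Remark \ref{stable}, to find a strongly stable ideal on each component. We do not know whether Theorem \ref{main} remains true in a fixed positive characteristic.

\end{document}
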